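\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\mm}{\mathfrak m}
\newcommand{\qq}{\mathfrak q}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Uc}{\mathcal U}
\newcommand{\Wc}{\mathcal W}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\height}{ht}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
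\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title[Absolute integral closure in characteristic zero]{Regularity over finite covers and the absolute integral closure in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be an excellent local domain containing $\Q$, and let $R^+$ be its absolute integral closure. Roberts, Singh and Srinivas asked whether $R^+$ is almost Cohen--Macaulay. We prove that it is when $\dim R=3$, which is the analog in equal characteristic zero of Heitmann's theorem. In any dimension, we show that $H^2_I(R^+)$ is almost zero for every ideal $I$ of height at least three. The proofs rest on a family of finite covers that obey the same bound on Castelnuovo--Mumford regularity as the powers of the Frobenius, but exist in every characteristic. We also answer a question of Bhatt, Iyengar and Ma for these rings: if $\Tor^R_i(R^+,k)=0$ for some $i\ge1$, where $k$ is the residue field, then $R$ is regular.
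\end{abstract}

\maketitle

\section{Introduction}
\label{intro}
Let $(R,\mm,k)$ be an excellent local domain. Its absolute integral closure $R^+$ is the integral closure of $R$ in an algebraic closure of its fraction field. This ring is often better behaved than $R$ itself. In characteristic $p>0$, Hochster and Huneke \cite{HH2} used the Frobenius to show that every system of parameters of $R$ is a regular sequence on $R^+$. In mixed characteristic and dimension three, Heitmann \cite{He} showed that the Koszul relations on parameters generate all relations up to multiplication by $p^{1/n}$, with $n$ arbitrarily large. Bhatt \cite{Bh} later proved that the $p$-adic completion of $R^+$ is Cohen--Macaulay in every dimension.

If $R$ contains $\Q$, the theorem of Hochster and Huneke has no literal analog. The trace splits every finite normal extension of $R$ off $R^+$, so its local cohomology survives. One may still hope that what survives is small. Fix a valuation $v$ on the fraction field of $R^+$ which is real-valued, non-negative on $R^+$ and positive on $\mm$. An $R^+$-module is {\em almost zero} if each of its elements is killed, for every $\varepsilon>0$, by some $c\in R^+$ with $v(c)<\varepsilon$. One calls $R^+$ {\em almost Cohen--Macaulay} if, for every system of parameters $x_1,\ldots,x_d$ of $R$, the modules
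\[
\frac{(x_1,\ldots,x_i)R^+:x_{i+1}}{(x_1,\ldots,x_i)R^+},\qquad 0\le i<d,
\]
are almost zero, while $R^+/(x_1,\ldots,x_d)R^+$ is not.

Roberts, Singh and Srinivas \cite{RSS} asked whether $R^+$ is almost Cohen--Macaulay in characteristic zero. The answer is yes for $d\le2$, because normal rings of that dimension are Cohen--Macaulay. For a graded domain $R$, they proved that the degree zero part of $H^2_\mm(R)$ is killed in finite extensions by elements of arbitrarily small degree, and they applied this to Segre products. Their proof uses the multiplication maps of the Albanese variety of $\Proj R$. Brenner and St\"abler \cite{BS} determined the associated closure operation for graded rings of dimension two. These methods need a grading, and to our knowledge the question has remained open already for $d=3$. We settle this case.

\begin{thm}
\label{main1}
Let $R$ be a three-dimensional excellent local domain containing $\Q$. Then $R^+$ is almost Cohen--Macaulay, for every choice of $v$.
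\end{thm}

Theorem \ref{main1} follows from a statement that holds in all dimensions.

\begin{thm}
\label{main2}
Let $R$ be an excellent local domain containing $\Q$, and let $I$ be an ideal of height at least $3$. Then $H^2_I(R^+)$ is almost zero.
\end{thm}

For $d\ge4$ the question also concerns the modules $H^i_\mm(R^+)$ with $3\le i<d$. We do not settle it there.

Our method has a parallel in the Frobenius characterization of Koszul algebras due to Nguyen and Vu \cite{NV}. Their idea is to retain only one feature of the Frobenius, its {\em order}, which is the factor by which it multiplies degrees. They measure a twisted module by its {\em regularity over the homomorphism}, and they keep this regularity under control while the order grows. So their argument works in any characteristic, as long as the ring has an endomorphism of order at least two. The rings of Theorem \ref{main2} need not have such endomorphisms. We use a regularity bound as the {\em definition} of order, and look for finite covers of large order. For a finite morphism $\pi:Y\to X$ of projective schemes, write $\reg_\pi\Fc$ for the Castelnuovo--Mumford regularity of $\pi_*\Fc$. The main technical result of the paper is the following.

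\begin{thm}
\label{cover_thm}
Let $X$ be an integral projective scheme of dimension $d\ge1$ over a noetherian local ring with infinite residue field. Then $X$ has a very ample line bundle $\Oc_X(1)$ with the following property. Given $\xi\in H^1(X,\Oc_X)$, a point $x\in X$ and an integer $n\ge2$, there are a finite flat surjection $\pi:Y\to X$ and an effective Cartier divisor $D$ on $Y$ such that
\begin{enumerate}[\quad\rm(i)]
\item $\pi^*\xi$ maps to zero in $H^1(Y,\Oc_Y(D))$;
\item $x\notin\pi(D)$;
\item $\reg_\pi\Oc_Y(-nD)\le d+2$.
\end{enumerate}
\end{thm}

The bound in (iii) does not depend on $n$. It is the bound satisfied by the $e$-th Frobenius for $n=p^e$; see Example \ref{Frobenius}.

The argument has three steps. We first cut out $Y$ by a polynomial of large degree on the affine line bundle defined by $\xi$. Heitmann \cite{He} also adjoins roots of a carefully chosen polynomial, and Brenner and St\"abler \cite{BS} also work in the projective closure of such a bundle. Our choice of polynomial, made in Section \ref{polynomials}, is dictated by (iii). Next, (iii) provides a function of bounded value that vanishes on $nD$. Its $n$-th root has small value and kills $\xi$. Finally, Grauert--Riemenschneider vanishing shows that every class in $H^2_I$ comes from some $\xi$ on a resolution of singularities. Only this last step uses characteristic zero.

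Sections \ref{background} and \ref{reg_over_covers} contain background and the notion of order, and Section \ref{proofs} contains the proofs of the theorems above. In Section \ref{Kunz} we use a cover of a similar kind to answer a question of Bhatt, Iyengar and Ma for excellent rings: in characteristic zero, the vanishing of one module $\Tor^R_i(R^+,k)$ with $i\ge1$ forces $R$ to be regular.

\section{Preliminaries}
\label{background}
\subsection*{Finite normal extensions}
Let $R$ be an excellent local domain. A {\em finite normal extension} of $R$ is a normal domain $S$ with $R\subseteq S\subseteq R^+$ that is module-finite over $R$. The ring $R^+$ is the directed union of these. Since $R$ is universally catenary, a prime of $S$ has the same height as its contraction to $R$. If $R$ contains $\Q$, then the field traces, divided by the degrees, define an $S$-linear retraction $R^+\to S$.

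The {\em dagger closure} $J^\dagger$ of an ideal $J\subseteq R$ was introduced by Hochster and Huneke \cite{HH1}. It consists of the $u\in R$ such that $cu\in JR^+$ for elements $c\in R^+$ of arbitrarily small value.

\subsection*{Regularity}
Let $X$ be projective over a noetherian ring, and let $\Oc_X(1)$ be very ample. A coherent sheaf $\Fc$ is {\em $r$-regular} if $H^i(X,\Fc(r-i))=0$ for all $i\ge1$. In that case $\Fc$ is $(r+1)$-regular and $\Fc(r)$ is globally generated \cite[Lecture 14]{Mum}. The usual proof by the Koszul complex of projective space works over any noetherian ring. The infimum of such $r$ is denoted by $\reg\Fc$.

We say that $\Oc_X(1)$ is {\em adapted} if it is very ample and
\begin{enumerate}[\quad\rm(a)]
\item $H^i(X,\Oc_X(j))=0$ for all $i,j\ge1$;
\item $H^0(X,\Oc_X(1))\otimes H^0(X,\Oc_X(j))\to H^0(X,\Oc_X(j+1))$ is surjective for all $j\ge1$.
\end{enumerate}
By Serre's theorems, every sufficiently high power of a very ample line bundle is adapted. This amounts to passing to a high Veronese subring.

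\subsection*{Resolutions and vanishing}
Every integral excellent scheme of characteristic zero has a blow-up that is regular \cite{Te}. We also need the Grauert--Riemenschneider theorem in this generality, which is due to Murayama \cite[Theorem A]{Mur}. It says that $R^ig_*\omega_X=0$ for $i>0$ if $g$ is a proper birational morphism from a regular scheme $X$ to an integral noetherian $\Q$-scheme with a dualizing complex. We use the following dual form; compare \cite{HO}.

\begin{lem}
\label{GR}
Let $S$ be an excellent normal domain containing $\Q$, and let $g:X\to\Spec S$ be projective and birational, with $X$ regular. For an ideal $I$ of $S$, put $Z=g^{-1}(V(I))$. Then $H^i_Z(X,\Oc_X)=0$ for $i<\height I$.
\end{lem}
\begin{proof}
Let $C=R\Gamma(X,\Oc_X)$, so that $H^i_Z(X,\Oc_X)=H^i_I(C)$. Let $\qq$ be a prime of $S$. The completion of $S_\qq$ is a normal domain, and the base change of $X$ to it is regular. By local and Grothendieck duality, $H^i_\qq(C_\qq)$ is Matlis dual to $H^{\height\qq-i}$ of the canonical sheaf of this base change. Hence $H^i_\qq(C_\qq)=0$ for $i<\height\qq$.

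Now let $i$ be minimal with $H^i_I(C)\ne0$, and let $\qq\supseteq I$ be an associated prime of this module. The spectral sequence $H^a_\qq(H^b_I(C)_\qq)\Rightarrow H^{a+b}_\qq(C_\qq)$ gives $H^i_\qq(C_\qq)\cong H^0_\qq(H^i_I(C)_\qq)\neq0$. Therefore $i\ge\height\qq\ge\height I$.
\end{proof}

\section{Regularity over finite covers}
\label{reg_over_covers}
In this section and the next, $X$ is an integral projective scheme of dimension $d\ge1$ over a noetherian local ring $(R,\mm,k)$, and $\Oc_X(1)$ is adapted. The twist $(j)$ always refers to $\Oc_X(j)$ or to its pull-back.

\subsection*{The order of a cover}
The next definition is a sheaf-theoretic counterpart of the regularity over a homomorphism of \cite[Section 4]{NV}.

\begin{defn}
Let $\pi:Y\to X$ be a finite surjection. The {\em regularity over $\pi$} of a coherent sheaf $\Fc$ on $Y$ is $\reg_\pi\Fc=\reg\pi_*\Fc$. If $D$ is an effective Cartier divisor on $Y$, we say that $(\pi,D)$ is a {\em cover of order $n$} if $\reg_\pi\Oc_Y(-nD)\le d+2$.
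\end{defn}

Since $\pi$ is affine, the map $\pi^*\pi_*\Fc\to\Fc$ is surjective. This gives the property of such covers that we will use.

\begin{lem}
\label{generation}
If $(\pi,D)$ is a cover of order $n$, then $\Oc_Y(-nD)(d+2)$ is globally generated. \qed
\end{lem}

\begin{ex}
\label{Frobenius}
Suppose that $X$ has characteristic $p>0$ and finite Frobenius. Let $\pi:X\to X$ be the $e$-th Frobenius, let $q=p^e$, and let $D$ be the divisor of a non-zero section of $\Oc_X(1)$. Then $\pi_*\Oc_X(-qD)\cong(\pi_*\Oc_X)(-1)$, and
\[
H^i(X,(\pi_*\Oc_X)(j))=H^i(X,\Oc_X(qj))=0\quad\text{for } i,j\ge1.
\]
So $(\pi,D)$ is a cover of order $q$. It satisfies Theorem \ref{cover_thm}(i) because $H^1(X,\Oc_X(D))=0$. Note that $\bigoplus_{j\ge0}H^0(X,(\pi_*\Oc_X)(j))$ is the $q$-th Veronese subring of the section ring of $X$, with the Veronese grading of \cite{NV}.
\end{ex}

\subsection*{Unipotent bundles}
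A vector bundle on $X$ is {\em unipotent} if it has a finite filtration whose successive quotients are isomorphic to $\Oc_X$. The dual of a unipotent bundle is unipotent. Regularity is bounded by the regularity of the pieces of a filtration, a principle that also underlies \cite[Proposition 6.1]{NV}. The resulting bounds do not depend on the rank.

\begin{lem}
\label{unipotent}
If $\Uc$ is unipotent and $j\ge1$, then $H^i(X,\Uc(j))=0$ for all $i\ge1$, and $\Uc(j)$ is globally generated.
\end{lem}
\begin{proof}
Both statements hold for $\Oc_X$. The first passes to extensions, and given the first, so does the second.
\end{proof}

\section{Covers defined by polynomials}
\label{polynomials}
\subsection*{The projective line bundle of a class}
Fix $\xi\in H^1(X,\Oc_X)=\Ext^1(\Oc_X,\Oc_X)$, and let
\begin{equation}
\label{extension}
0\to\Oc_X\xrightarrow{\ \tau\ }\Gc\to\Oc_X\to0
\end{equation}
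be the corresponding extension. Put $\Fc_j=\Sym^j\Gc$ for $j\ge0$, and $\Fc_{-1}=0$. Multiplication by $\tau$ gives inclusions $\Fc_0\subseteq\Fc_1\subseteq\cdots$, whose union is the algebra $\Sym\Gc/(\tau-1)$. Locally this algebra is a polynomial ring $\Oc_X[T]$, where $T$ is a lift of $1$ to $\Gc$, and $\Fc_j$ consists of the polynomials of degree at most $j$. Another lift differs from $T$ by a function on $X$. So the coefficient of $T^j$ gives a global isomorphism $\Fc_j/\Fc_{j-1}\cong\Oc_X$, and these isomorphisms are compatible with products. We call this coefficient the {\em leading coefficient}. In particular, $\Fc_j/\Fc_i$ is unipotent for all $i\le j$.

Let $\rho:P=\Proj\Sym\Gc\to X$ be the associated $\mathbb P^1$-bundle. The section $\tau$ of the tautological line bundle defines a Cartier divisor $\Sigma\subseteq P$, which maps isomorphically to $X$. We have $\rho_*\Oc_P(j\Sigma)=\Fc_j$ for $j\ge0$.

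\begin{lem}
\label{killing}
The class $\rho^*\xi$ maps to zero in $H^1(P,\Oc_P(\Sigma))$.
\end{lem}
\begin{proof}
The tautological map $\rho^*\Gc\to\Oc_P(\Sigma)$ extends the inclusion $\Oc_P\to\Oc_P(\Sigma)$. So the pull-back of \eqref{extension} splits after push-out along that inclusion.
\end{proof}

\subsection*{Direct images}
Let $N\ge1$ and $f\in H^0(X,\Fc_N(1))$. View $f$ as a section of $\Oc_P(N\Sigma)(1)$, and let $Y\subseteq P$ be its zero scheme. Let $\pi:Y\to X$ be the projection, and put $D=Y\cap\Sigma$. Under the isomorphism $\Sigma\cong X$, the scheme $D$ is the zero scheme of the leading coefficient of $f$. For $e\ge0$, multiplication by $f$ maps $\Fc_e$ to $\Fc_{N+e}(1)$. Write
\[
f^\vee:\Fc_{N+e}^\vee(-1)\longrightarrow\Fc_e^\vee
\]
for its transpose. The following computation is familiar from the theory of binary forms; see \cite{Wo}.

\begin{lem}
\label{direct_image}
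Assume that the section $f$ of $\Fc_N(1)$ vanishes at no point of $X$, and that its leading coefficient is not the zero section. Then $\pi$ is finite and flat of degree $N$, and $D$ is an effective Cartier divisor on $Y$. For $n=e+2$ there is an exact sequence
\begin{equation}
\label{key_sequence}
0\to\pi_*\Oc_Y(-nD)\to\Fc_{N+e}^\vee(-1)\xrightarrow{\ f^\vee\ }\Fc_e^\vee\to0.
\end{equation}
\end{lem}
\begin{proof}
On every fiber of $\rho$, the section $f$ is a non-zero binary form of degree $N$. So $\pi$ is finite and flat of degree $N$. By flatness, the associated points of $Y$ lie over the generic point of $X$. They are not in $D$, so $D$ is a Cartier divisor, and $\Oc_Y(D)=\Oc_P(\Sigma)|_Y$.

Apply $R\rho_*$ to
\[
0\to\Oc_P(-(N+n)\Sigma)(-1)\xrightarrow{\ f\ }\Oc_P(-n\Sigma)\to\Oc_Y(-nD)\to0.
\]
We have $\rho_*\Oc_P(-n\Sigma)=0$ and $R^1\pi_*=0$. Since $\det\Gc\cong\Oc_X$, the product
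\[
\rho_*\Oc_P(j\Sigma)\otimes R^1\rho_*\Oc_P(-(j+2)\Sigma)\to R^1\rho_*\Oc_P(-2\Sigma)\cong\Oc_X
\]
is a perfect pairing for each $j\ge0$; see \cite[Exercise III.8.4]{Ha}. It identifies $R^1\rho_*\Oc_P(-(j+2)\Sigma)$ with $\Fc_j^\vee$, and the map induced by $f$ with $f^\vee$.
\end{proof}

\subsection*{The choice of the polynomial}
By Lemma \ref{unipotent}, the last two terms of \eqref{key_sequence} have regularity bounded independently of $N$ and $e$. To bound the regularity of the first term, we need surjectivity of the map induced by $f^\vee$ on sections,
\begin{gather*}
\Phi_f:\Hom(\Fc_{N+e},\Oc_X(d))\longrightarrow\Hom(\Fc_e,\Oc_X(d+1)),\\
\Phi_f(\lambda)(g)=\lambda(fg).
\end{gather*}
We achieve this by placing generators of $H^0(X,\Oc_X(1))$ in widely separated coefficients of $f$.

\begin{prop}
\label{choice}
Assume that $k$ is infinite. For every $e\ge0$ and $x\in X$, there are $N\ge1$ and $f\in H^0(X,\Fc_N(1))$ such that $\Phi_f$ is surjective and the leading coefficient of $f$ does not vanish at $x$.
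\end{prop}
\begin{proof}
Let $a_1,\ldots,a_s$ generate the $R$-module $H^0(X,\Oc_X(1))$, numbered so that $a_s$ does not vanish at $x$. Put $N_i=i(e+1)$ and $N=N_s$. By Lemma \ref{unipotent}, $H^1(X,\Fc_{N_i-1}(1))=0$. So there is a section $f_i\in H^0(X,\Fc_{N_i}(1))$ with leading coefficient $a_i$. We regard all the $f_i$ as sections of $\Fc_N(1)$, and we look for $f$ of the form
\[
f=tf_1+t^2f_2+\cdots+t^sf_s,\qquad t\in R\setminus\mm.
\]
The leading coefficient of any such $f$ is $t^sa_s$, which does not vanish at $x$.

Let $1\le i\le s$ and $0\le l\le e$, and let $b$ range over a finite generating set of $H^0(X,\Oc_X(d))$. Choose a map
\[
\lambda_{i,l,b}:\Fc_{N+e}\to\Oc_X(d)
\]
that vanishes on $\Fc_{N_i+l-1}$ and induces $b$ on $\Fc_{N_i+l}/\Fc_{N_i+l-1}\cong\Oc_X$. Such a map exists, because the obstruction lies in
\[
\Ext^1(\Fc_{N+e}/\Fc_{N_i+l},\Oc_X(d)),
\]
which is zero by Lemma \ref{unipotent}. Put $M=\Hom(\Fc_e,\Oc_X(d+1))$, a finitely generated $R$-module, and let $\mu_{i,l,b}=\Phi_{f_i}(\lambda_{i,l,b})\in M$.

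We claim that the $\mu_{i,l,b}$ generate $M$. Let $M_l\subseteq M$ consist of the maps vanishing on $\Fc_{l-1}$. Then $M_0=M$ and $M_{e+1}=0$, and restriction to $\Fc_l/\Fc_{l-1}$ embeds $M_l/M_{l+1}$ in $H^0(X,\Oc_X(d+1))$. Since $f_i\Fc_{l-1}\subseteq\Fc_{N_i+l-1}(1)$, we have $\mu_{i,l,b}\in M_l$. Its image in $H^0(X,\Oc_X(d+1))$ is $a_ib$. These products generate $H^0(X,\Oc_X(d+1))$ because $\Oc_X(1)$ is adapted. So for each $l$ the $\mu_{i,l,b}$ generate $M_l/M_{l+1}$, and the claim follows.

If $j<i$, then $N_j+e\le N_i-1$. Hence $f_j\Fc_e\subseteq\Fc_{N_i-1}(1)$ and $\Phi_{f_j}(\lambda_{i,l,b})=0$. As $\Phi_f$ is linear in $f$, we obtain
\begin{equation}
\label{perturbation}
t^{-i}\,\Phi_f(\lambda_{i,l,b})=\mu_{i,l,b}+\sum_{j>i}t^{j-i}\,\Phi_{f_j}(\lambda_{i,l,b}).
\end{equation}
Select some of the $\mu_{i,l,b}$ that form a basis of $M/\mm M$. With respect to this basis, the determinant of the corresponding right-hand sides of \eqref{perturbation} is a polynomial over $k$ in the residue class of $t$, with constant term $1$. Since $k$ is infinite, there is a unit $t$ for which this determinant is non-zero. Then $\Phi_f$ is surjective by Nakayama's lemma.
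\end{proof}

\section{Proofs of the main results}
\label{proofs}
\subsection*{Proof of Theorem \ref{cover_thm}}
Choose an adapted $\Oc_X(1)$, put $e=n-2$, and take $f$ from Proposition \ref{choice}. The non-zero bundle $\Fc_e^\vee(d+1)$ is globally generated, and all of its sections lie in the image of $\Phi_f$. If $f$ vanished at a point, all of these sections would vanish there. So $f$ vanishes nowhere, and Lemma \ref{direct_image} applies. Assertion (i) follows by restricting Lemma \ref{killing} to $Y$. Assertion (ii) holds because the leading coefficient of $f$ does not vanish at $x$.

For (iii), put $\Wc=\pi_*\Oc_Y(-nD)$. By \eqref{key_sequence} and Lemma \ref{unipotent}, the module $H^1(X,\Wc(d+1))$ is the cokernel of $\Phi_f$, which is zero. For $2\le i\le d$, the sequence
\[
H^{i-1}(\Fc_e^\vee(d+2-i))\to H^i(\Wc(d+2-i))\to H^i(\Fc_{N+e}^\vee(d+1-i))
\]
is exact, and its outer terms vanish by Lemma \ref{unipotent}. There is no cohomology in degrees above $d$. Thus $\Wc$ is $(d+2)$-regular. \qed

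\subsection*{Proofs of Theorems \ref{main2} and \ref{main1}}
The next statement converts covers of large order into annihilators of small value.

\begin{prop}
\label{small}
Let $R$ be an excellent local domain of positive dimension with infinite residue field, and let $S$ be a finite normal extension of $R$. Let $X\to\Spec S$ be projective and birational, with $X$ integral. Given $\xi\in H^1(X,\Oc_X)$ and $\varepsilon>0$, there are a finite normal extension $S'\supseteq S$ and an element $c\in S'$ with $v(c)<\varepsilon$ such that
\[
c\,\xi=0\quad\text{in } H^1(X',\Oc_{X'}),
\]
where $X'$ is the normalization of $X$ in the fraction field of $S'$.
\end{prop}
\begin{proof}
Let $K$ be the fraction field of $R^+$, and let $V\subseteq K$ be the valuation ring of $v$. The scheme $X$ is projective over $R$, so the generic point $\Spec K\to X$ extends to a map $\Spec V\to X$. Let $x$ be the image of the closed point. Put $d=\dim X$, and take $\Oc_X(1)$ from Theorem \ref{cover_thm}.

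Since $X$ is birational to $\Spec S$, the $S$-module $H^0(X,\Oc_X(-1))$ has rank one. Fix a non-zero element $h$ of it. Pulling $h$ back to $\Spec V$ and trivializing the line bundle there, we get a well-defined real number $v(h)\ge0$. Choose $n\ge2$ with
\[
(d+2)\,v(h)<n\varepsilon,
\]
and let $(\pi,D)$ be the cover given by Theorem \ref{cover_thm} for $\xi$, $x$ and $n$.

The field $K$ is algebraically closed and $\pi$ is finite and surjective. So $\Spec K\to X$ lifts to $Y$, and the lift extends to a map $\Spec V\to Y$ over $X$. The image $y$ of the closed point lies over $x$, hence $y\notin D$. By Lemma \ref{generation}, some section $\sigma$ of $\Oc_Y(-nD)(d+2)$ does not vanish at $y$. Then
\[
h^{d+2}\sigma\in H^0(Y,\Oc_Y(-nD))\subseteq H^0(Y,\Oc_Y).
\]
Let $b\in K$ be the image of this function. It lies in $R^+$ because $Y$ is proper over $R$. Since $y\notin D$ and $\sigma$ is a generator at $y$, we have $v(b)=(d+2)v(h)$. Let $c\in R^+$ be an $n$-th root of $b$. Then $v(c)<\varepsilon$.

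Choose a finite normal extension $S'\supseteq S$ that contains $c$ and whose fraction field contains the residue field of the image of $\Spec K\to Y$. As $Y$ is finite over $X$, the map $X'\to X$ factors through $Y$. The generic point of $X'$ does not map into $D$, so $D$ pulls back to an effective Cartier divisor $D'$ on $X'$. We have $c^n=b\in H^0(X',\Oc_{X'}(-nD'))$ and $X'$ is normal, so $c\in H^0(X',\Oc_{X'}(-D'))$. Therefore multiplication by $c$ factors as
\[
\Oc_{X'}\to\Oc_{X'}(D')\to\Oc_{X'}.
\]
The first map kills the pull-back of $\xi$ by Theorem \ref{cover_thm}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $\eta\in H^2_I(R^+)$ and $\varepsilon>0$. The class $\eta$ comes from $H^2_I(S)$ for some finite normal extension $S$, and we use the same letter for a preimage. Put $U=\Spec S\setminus V(IS)$, so that $H^2_I(S)=H^1(U,\Oc_U)$. Let $g:X\to\Spec S$ be a blow-up with $X$ regular, and put $Z=X\setminus g^{-1}(U)$. We have $\height IS\ge3$, so $H^2_Z(X,\Oc_X)=0$ by Lemma \ref{GR}. The exact sequence
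\[
H^1(X,\Oc_X)\to H^1(g^{-1}(U),\Oc_X)\to H^2_Z(X,\Oc_X)
\]
shows that $g^*\eta$ is the restriction of a class $\xi\in H^1(X,\Oc_X)$.

Take $S'$, $c$ and $X'$ from Proposition \ref{small}. Let $g':X'\to\Spec S'$ be the induced morphism, and let $U'\subseteq\Spec S'$ be the preimage of $U$. Then $c\eta$ pulls back to zero in $H^1(g'^{-1}(U'),\Oc_{X'})$. The morphism $g'$ is proper and birational and $S'$ is normal, so $g'_*\Oc_{X'}=\Oc_{\Spec S'}$. By the Leray spectral sequence, the map
\[
H^2_I(S')=H^1(U',\Oc_{U'})\longrightarrow H^1(g'^{-1}(U'),\Oc_{X'})
\]
is injective. Hence $c\eta=0$ in $H^2_I(S')$, and so also in $H^2_I(R^+)$.
\end{proof}

Theorem \ref{main2} yields colon-capturing for three parameters, in any dimension.

\begin{cor}
\label{colon}
Let $R$ be an excellent local domain containing $\Q$, and let $x,y,z$ be part of a system of parameters. Then $x,y$ is a regular sequence on $R^+$, and
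\[
\frac{(x,y)R^+:z}{(x,y)R^+}
\]
is almost zero. In particular, $(x,y):_Rz\subseteq(x,y)^\dagger$.
\end{cor}
\begin{proof}
Put $I=(x,y,z)$. In each finite normal extension $S$, the ideals $(x,y)S$ and $IS$ have heights $2$ and $3$. By Serre's condition $(S_2)$, the sequence $x,y$ is $S$-regular and $H^0_I(S)=H^1_I(S)=0$. Both facts pass to $R^+$. The long exact sequences for multiplication by $x$ and by $y$ give $H^0_I(R^+/xR^+)=0$ and injections
\[
H^0_I(R^+/(x,y)R^+)\hookrightarrow H^1_I(R^+/xR^+)\hookrightarrow H^2_I(R^+).
\]
The module in the statement is a submodule of the first term, so Theorem \ref{main2} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $x,y,z$ be a system of parameters. By Corollary \ref{colon}, the colon modules for $i=0,1$ are zero and the one for $i=2$ is almost zero. Any $c$ that kills the class of $1$ in $R^+/(x,y,z)R^+$ satisfies $v(c)\ge\min\{v(x),v(y),v(z)\}>0$. So this quotient is not almost zero.
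\end{proof}

Proposition \ref{small} also gives a Brian\c con--Skoda theorem for dagger closure. A bar denotes integral closure.

\begin{cor}
\label{BS}
Let $R$ be an excellent local domain containing $\Q$, and let $J=(x,y)$ be an ideal generated by two elements. Then $\overline{J^2}\subseteq J^\dagger$.
\end{cor}
\begin{proof}
We may assume that $J$ is proper and non-zero. Let $S$ be the normalization of $R$, and let $X$ be the normalized blow-up of $JS$. The line bundle $\Lc=J\Oc_X$ is generated by $x$ and $y$, so the Koszul complex
\[
0\to\Oc_X\to\Lc\oplus\Lc\xrightarrow{(x\ y)}\Lc^2\to0
\]
is exact. An element $u\in\overline{J^2}$ is a section of $\Lc^2$. Apply Proposition \ref{small} to its image $\xi\in H^1(X,\Oc_X)$. The Koszul complex stays exact on $X'$, so $cu=x\alpha+y\beta$ with $\alpha,\beta\in H^0(X',J\Oc_{X'})\subseteq S'$.
\end{proof}

\subsection*{Examples}
The first example shows that Theorem \ref{main1} cannot be strengthened to exact vanishing. In the second, the resolution has only rational exceptional curves, so the method of \cite{RSS} has no Albanese variety to work with.

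\begin{ex}
(i) Let $R$ be the Segre product of $\mathbb C[x,y,z]/(x^3+y^3+z^3)$ and $\mathbb C[s,t]$, localized at its graded maximal ideal. It is normal of dimension three, and $H^2_\mm(R)\cong\mathbb C$. Since $R$ splits off $R^+$, the module $H^2_\mm(R^+)$ is non-zero. The image of $H^2_\mm(R)$ is covered by the results of \cite{RSS}. Theorem \ref{main2} also covers the classes that come from other finite extensions, graded or not.

(ii) Let $R=\mathbb C[[x,y,z]]/(xyz+x^4+y^4+z^4)$, a cusp singularity of multiplicity $3$. Put $J=(x-z,y-z)$. Then $R/J\cong\mathbb C[z]/(z^3)$ has length $3$, so $J$ is a reduction of $\mm$ and $z^2\in\overline{J^2}\setminus J$. As $R$ is normal, $z^2\notin JR^+$. On the other hand, $z^2\in J^\dagger$ by Corollary \ref{BS}.
\end{ex}

\section{Remarks on Kunz's theorem and open questions}
\label{Kunz}
\subsection*{Detecting regularity}
In characteristic $p$, the Frobenius detects regularity by Kunz's theorem \cite{K}, and it detects the Koszul property by \cite{NV}. Bhatt, Iyengar and Ma \cite{BIM} proved that an excellent local domain of characteristic $p$ is regular if $\Tor_i^R(R^+,k)=0$ for some $i\ge1$. They asked whether this also holds for local domains containing $\Q$. Patankar \cite{Pa} gave a positive answer for graded rings of dimension two. Ma and Schwede \cite{MS} obtained a related criterion in characteristic zero, with derived direct images along regular alterations in place of finite extensions. We answer the question for all excellent rings.

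\begin{thm}
\label{Kunz_thm}
Let $(R,\mm,k)$ be an excellent local domain containing $\Q$, and let $i\ge1$. Then $\Tor^R_i(R^+,k)=0$ if and only if $R$ is regular and $i\ge\dim R-1$.
\end{thm}

As in Section \ref{polynomials}, we cut out a cover by one equation and compute its direct image. This time the projective line is replaced by an elliptic curve, whose $H^1$ produces a syzygy module of the maximal ideal.

\begin{prop}
\label{summand}
Let $R$ be as in Theorem \ref{Kunz_thm}, with $\dim R\ge2$. Let $S$ be its normalization, let $x_1,\ldots,x_n$ generate $\mm$, and put
\[
\Omega=\Ker\big(S^n\xrightarrow{(x_1\ \cdots\ x_n)}S\big).
\]
Then $S\oplus\Omega$ is isomorphic, as an $R$-module, to a finite direct sum of finite normal extensions of $R$.
\end{prop}
\begin{proof}
Let $X\to\Spec S$ be projective and birational, with $X$ regular and $\Lc=\mm\Oc_X$ invertible. Let $E$ be an elliptic curve over $\Q$, and let $\Nc$ be a line bundle of degree $n$ on it. Since $n\ge2$, a basis $\sigma_1,\ldots,\sigma_n$ of $H^0(E,\Nc)$ has no common zero. The scheme $Z=X\times_\Q E$ is regular and projective over $R$, and the sections $x_i\sigma_j$ generate $\Lc\boxtimes\Nc$. For $a=(a_{ij})\in\mathrm{GL}_n(\Q)$, let $Y\subseteq Z$ be the zero scheme of
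\[
f=\sum_{i,j}a_{ij}x_i\sigma_j=\sum_jy_j\sigma_j,\qquad y_j=\sum_ia_{ij}x_i.
\]

We first choose $a$ so that $Y$ is regular. Partition the closed fiber of $Z\to\Spec R$ into finitely many smooth locally closed $k$-subschemes. By Bertini's theorem in characteristic zero \cite[Corollary III.10.9]{Ha}, for all $a$ in a dense open set of matrices over $k$, the zero scheme of $f$ on each piece is empty or a smooth divisor. This open set contains an invertible rational matrix, which we fix. At a point of $Y$ in the closed fiber, a local equation of $Y$ is not in the square of the maximal ideal of the piece through that point. So it is not in the square of the maximal ideal of $Z$ either. Thus $Y$ is regular at all of its closed points, and hence everywhere.

The $y_j$ generate $\Lc$ and the $\sigma_j$ are linearly independent, so $f$ is non-zero on each fiber of $Z\to X$. Hence $\pi:Y\to X$ is finite and flat of degree $n$. Pushing forward the sequence $0\to(\Lc\boxtimes\Nc)^{-1}\to\Oc_Z\to\Oc_Y\to0$ gives an exact sequence
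\[
0\to\Oc_X\to\pi_*\Oc_Y\to\Lc^{-1}\otimes_\Q H^1(E,\Nc^{-1})\xrightarrow{\ f\ }\Oc_X\otimes_\Q H^1(E,\Oc_E).
\]
By Serre duality, the $\sigma_j$ form a basis of the space of linear maps from $H^1(E,\Nc^{-1})$ to the line $H^1(E,\Oc_E)$. So the last map is $(y_1\ \cdots\ y_n):(\Lc^{-1})^{\oplus n}\to\Oc_X$. The first map is split by $\frac1n$ times the trace.

We have $H^0(X,\Oc_X)=S$. A section of $\Lc^{-1}$ is a rational function that is regular on $\Spec S\setminus V(\mm S)$. Since $S$ is normal and $\height\mm S\ge2$, it follows that $H^0(X,\Lc^{-1})=S$. Therefore
\[
H^0(Y,\Oc_Y)\cong S\oplus\Ker\big(S^n\xrightarrow{(y_1\ \cdots\ y_n)}S\big)\cong S\oplus\Omega.
\]
The connected components of $Y$ are regular and proper over $R$, and they dominate $X$ by flatness. So their rings of functions are isomorphic to finite normal extensions of $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Kunz_thm}]
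Put $d=\dim R$; we may assume that $d\ge1$. Each finite normal extension $B$ is a direct summand of $R^+$, and $R^+$ is their directed union. So $\Tor_i^R(R^+,k)=0$ if and only if every such $B$ has projective dimension less than $i$ over $R$.

Assume that this holds. If $d=1$, then the normalization $S$ is free by the Auslander--Buchsbaum formula. It has rank one, so $R=S$ is regular. If $d\ge2$, then $S$ and $\Omega$ have projective dimension less than $i$, by Proposition \ref{summand}. The exact sequence
\[
0\to\Omega\to S^n\to S\to S/\mm S\to0
\]
shows that the non-zero $k$-vector space $S/\mm S$ has finite projective dimension. Hence $R$ is regular and $S=R$. Taking $n=d$, we find that $\Omega$ is the second syzygy of $k$. It has projective dimension $d-2$, so $i\ge d-1$.

Conversely, if $R$ is regular, then each $B$ has depth at least $\min\{2,d\}$. So its projective dimension is at most $\max\{d-2,0\}$, which is less than $i$.
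\end{proof}

\subsection*{Final remarks}
Theorem \ref{cover_thm} is limited to $H^1$, because a class in higher cohomology does not define a projective line bundle. In Example \ref{Frobenius} there is no such limitation, since $H^i(X,\Oc_X(D))=0$ for all $i\ge1$.

\begin{quest}
Let $X$ be an integral projective scheme over a local $\Q$-algebra, and let $\xi\in H^i(X,\Oc_X)$ with $i\ge2$. Are there covers $(\pi,D)$ of arbitrarily large order such that $\pi^*\xi$ maps to zero in $H^i(Y,\Oc_Y(D))$?
\end{quest}

The case $i=2$ is the natural next step toward the question of Roberts, Singh and Srinivas in dimension four. A second problem is to remove the bound on the number of generators in Corollary \ref{BS}.

\begin{quest}
Let $R$ be an excellent local domain containing $\Q$, and let $J$ be an ideal generated by $r$ elements. Is $\overline{J^r}\subseteq J^\dagger$?
\end{quest}

\end{document}
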